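# Additive parameters of random planar graphs are asymptotically normal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a central limit theorem, with convergence of all moments, for every parameter of the uniform labelled planar graph that is additive over components and changes little when an edge is deleted. It covers the number of copies of any fixed connected graph and the number of vertices of a given degree. It also covers non-local parameters such as the independence number, the matching number, the maximum cut and the logarithm of the number of spanning trees. In all these examples the variance is of linear order. We prove corresponding limit theorems for uniform planar maps and for 3-connected planar maps.

## 1. Introduction

### Previous results

Drmota, Hainzl and Wormald [7] proved a central limit theorem for the number of occurrences of a pattern with simple boundary in a uniform planar map, using the moment method of Gao and Wormald [13]. Hainzl [16] removed the boundary assumption and also treated patterns in bipartite and 2-connected maps. Drmota and Hainzl [6] treated patterns in simple triangulations, and Drmota and Salvy [10] transferred such theorems between classes of maps. For the number of cut vertices of a random map, Drmota, Noy and Stufler [8] proved a law of large numbers and conjectured asymptotic normality.

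Less is known for random planar *graphs*. Giménez and Noy [14] and Giménez, Noy and Rué [15] proved normal limit laws for parameters that the connectivity decomposition records, such as the numbers of edges, blocks, cut vertices and pendant copies of a graph. First-order results are known for degree counts [5, 20] and, through Stufler's local limit theorem [22], for subgraph counts. Subgraph counts are known to be asymptotically normal in subcritical classes [9], which exclude planar graphs, and for triangles in cubic planar graphs [19]. To our knowledge, no limit law was known even for the number of triangles in a random planar graph.

### New results

Let $|G|$ be the number of vertices of $G$, let $\Delta(G)$ be its maximum degree, and put $\Lambda(G)=\Delta(G)+\log(3+|G|)$. A real isomorphism invariant $F$ of finite simple planar graphs is **tame** if there are constants $C,\kappa\ge0$ such that
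$$F(G\sqcup G')=F(G)+F(G'),\qquad |F(G)-F(G-e)|\le C\Lambda(G)^\kappa \tag{1}$$
for all $G,G'$ and all edges $e$ of $G$. Here are three kinds of examples.

* *Local sums* $\sum_v f(\text{ball of radius } r\text{ around }v)$, where $|f|$ is bounded by a polynomial in the number of edges of the ball. These include degree counts and counts of connected subgraphs, induced or not.
* Additive Lipschitz parameters ($\kappa=0$), such as the independence, matching and domination numbers, the maximum cut, and the rank of the adjacency matrix.
* The logarithm of the number of spanning trees, summed over components. Deleting a bridge does not change it. Deleting another edge changes it by at most $\log|G|$, by edge exchange along a fixed cycle.

Call a sequence $X_n$ **Gaussian** if, for some $\mu\in\mathbb R$ and $\sigma\ge0$,
$$\frac{X_n-\mu n}{\sqrt n}\longrightarrow\mathcal N(0,\sigma^2)$$
in distribution and with all moments. In particular $\mathbb EX_n=\mu n+o(\sqrt n)$ and $\operatorname{Var}X_n=\sigma^2n+o(n)$.

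**Theorem 1.** *Let $G_n$ be uniform among the planar graphs on $\{1,\dots,n\}$, or among the connected ones. For every tame $F$, the sequence $F(G_n)$ is Gaussian, with the same $\mu,\sigma$ in both models.*

Tame parameters form a vector space, so any finitely many of them converge jointly.

**Theorem 2.** *In Theorem 1, $\sigma>0$ for each of the following:*

1. *the number of copies, or of induced copies, of any connected planar graph with at least two vertices;*
2. *the number of vertices of degree $k$, for any $k\ge1$;*
3. *the logarithm of the number of spanning trees.*

*If $\kappa=0$, then $\sigma=0$ if and only if $F(G)-\mu|G|$ is bounded on connected planar graphs. In particular, $\sigma>0$ for the five Lipschitz parameters listed above.*

For a planar map $M$, let $Q(M)$ be its radial quadrangulation. It has a black vertex for each vertex of $M$, a white vertex for each face, and an edge for each corner. Tameness is defined by (1) also for invariants of disjoint unions of properly two-coloured planar maps.

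**Theorem 3.**

*(a) Let $M_n$ be a uniform rooted planar map with $n$ edges. Then $F(Q(M_n))$ is Gaussian for every tame invariant $F$ of two-coloured maps. In particular, the number of cut vertices and the number of occurrences of any pattern with an inner face are Gaussian, and both have $\sigma>0$.*

*(b) Fix $x>0$. Let $K_m$ be a rooted 3-connected planar map with $m$ edges, chosen with probability proportional to $x^{|K|}$. Then $F(K_m)$ is Gaussian for every tame graph parameter $F$.*

Part (a) contains the theorems of [7, 16] for general maps and proves the conjecture of [8]. We do not compute $\mu$ and $\sigma$.

### Method and conventions

Tree bijections cut a random map into three conditionally independent pieces along a boundary of length $n^{1/4+o(1)}$. This is much smaller than $\sqrt n$, so a tame parameter is almost additive over the pieces. Section 2 shows that this alone forces a Gaussian limit, and Sections 3 and 4 apply it to maps. Sections 5 and 6 pass to planar graphs through their giant 3-connected component. Section 7 treats the variance.

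The three-way split is a discrete form of Aldous's decomposition [1], and we analyse it in the spirit of the contraction method [18]. The exponent $1/4$ and the description by a decorated giant component are familiar from [3, 15, 22].

Constants $c,C>0$ may change from line to line, and $\varepsilon>0$ is arbitrarily small. An event is *negligible* if its probability is $O(n^{-A})$ for every $A$, where $n$ (or $m$) is the size parameter. Its complement then holds *with overwhelming probability* (w.o.p.). Since $\Lambda$ is monotone under taking subgraphs,
$$\text{deleting $j$ vertices and edges changes $F$ by at most }Cj\Lambda(G)^C. \tag{2}$$
In particular $|F(G)|\le C|G|\Lambda(G)^C$.

## 2. Almost additive functions of binary trees

### Two tree models

A *tree* is a plane tree with $n\ge1$ nodes, each having three half-edges. Of these half-edges, $2(n-1)$ are paired into edges and the other $n+2$ are *stems*. Every half-edge has a sign $\pm$, and the two halves of an edge have opposite signs.

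* **Model I.** The three signs at a node are equal. The node is black if they are $+$ and white otherwise. A tree has weight $x^{\#\text{black nodes}}$.
* **Model II.** The three signs at a node are not all equal. Every tree has weight 1.

A tree is *planted* if one stem, its root, is distinguished. Let $T_n$ be a planted tree with $n$ nodes, chosen with probability proportional to its weight. Let $T_n^s$ be $T_n$ conditioned on its root having sign $s$. Nodes and half-edges may also carry independent random marks, with one fixed law for nodes and one for half-edges.

The generating functions $R_s$ of trees with root sign $s$ satisfy
$$\text{I: }\ R_+=xz(1+R_-)^2,\quad R_-=z(1+R_+)^2;\qquad \text{II: }\ R_\pm=R=3z(1+R)^2.$$
These systems are positive, irreducible, nonlinear and aperiodic. By the Drmota–Lalley–Woods theorem [11, §VII.6], the $R_s$ have a common, unique dominant singularity $z_0$, of square-root type, and
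$$z_0^n[z^n]R_s=a_sn^{-3/2}\bigl(1+O(1/n)\bigr),\qquad a_s>0. \tag{3}$$
Thus $T_n^s$ is a two-type Galton–Watson tree conditioned on an event of probability $\asymp n^{-3/2}$. In the unconditioned tree, a half-edge of sign $s$ pointing away from the root is a stem with probability $1/(1+R_{-s}(z_0))$.

Label the corners by walking around the tree, as follows.

* In Model I, the label rises by 2 at a stem and falls by 1 along each side of an edge. Going around a branch (a stem, or an edge with everything beyond it) adds 2. A full turn adds 6.
* In Model II, insert a fourth half-edge, a *bud*, between the two equal signs at each node. Give it the opposite sign, so that signs alternate. The label rises by 1 at a bud and falls by 1 at a stem. Going around a branch adds $-1$.

In Model I, a *plateau* is a set of stems, within one turn, that start at the same label and have no smaller label between them.

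**Lemma 4.** *The following hold w.o.p. in $T_n$.*

*(a) The number $L_s$ of stems of sign $s$ is $l_sn+O(n^{2/3})$, for constants $l_s>0$.*

*(b) The labels in one turn lie in an interval of length $O(n^{1/4+\varepsilon})$.*

*(c) In Model I, every plateau has at most $n^\varepsilon$ stems.*

*Proof.* (a) Give each node the sign of its half-edge pointing to the root, and let $N_\pm$ count the nodes of each sign. Explore the unconditioned tree node by node and apply Azuma's inequality to the first $n$ steps. After conditioning on size $n$, w.o.p.
$$N_+=\alpha N_++\alpha'N_-+O(n^{2/3}),$$
and each $L_s$ is within $O(n^{2/3})$ of a fixed nonzero, nonnegative combination of $N_+$ and $N_-$. Here $\alpha$ and $\alpha'$ are the mean numbers of $+$ children of a $+$ node and of a $-$ node. We have $\alpha'>0$, while $\alpha=0$ in Model I and $\alpha=2/3$ in Model II. Together with $N_++N_-=n$, this gives (a).

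(b) For $z_0/2\le z\le z_0$, the generating function of planted trees with a marked node at depth $h$ is within constant factors of $\lambda(z)^h$. Here $\lambda^2=4xz^2(1+R_+)(1+R_-)$ in Model I and $\lambda=6z(1+R)$ in Model II. The sum over $h$ converges for $z<z_0$, so $\lambda(z_0)\le1$. The square-root expansion then gives $\lambda(z_0(1-1/n))\le1-c/\sqrt n$. Hence the expected number of nodes at depth $h$ is at most $Cn^{3/2}e^{-ch/\sqrt n}$, and w.o.p. the height is at most $n^{1/2+\varepsilon}$.

Choose a uniform node and condition on its depth. The left and right turns on its ancestral line are independent and uniform, as are the bud positions on that line in Model II. The label increments along the line are therefore independent and centred. They are uniform on $\{-1,1\}$ in Model I. In Model II they equal $-1,0,1$ with probabilities $\frac16,\frac23,\frac16$. Hoeffding's inequality and a union bound over nodes give (b).

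(c) Explore the unconditioned tree in contour order. Given the past, each newly met half-edge is a stem with probability at most some $q<1$. If it is not a stem, the label falls at once. So the probability that the $j$th half-edge met starts a plateau of $d$ stems not passing the root is at most $q^d$. Sum over $j\le2n$ and condition on the size. A plateau passing the root splits into two such plateaus and possibly the root stem. ∎

If $g$ does not depend on the planting, then replanting at a uniform stem gives
$$\mathbb E\,g(T_n^s)=\mathbb E\bigl[g(T_n)\,L_s/\mathbb EL_s\bigr]. \tag{4}$$
By Lemma 4(a), the density $L_s/\mathbb EL_s$ is bounded, and it is $1+O(n^{-1/3})$ w.o.p.

### The split

Choose two further distinct stems of $T_n$ uniformly. The paths joining these two stems and the root meet at a node $o$. Removing $o$ leaves three possibly empty trees $T^1,T^2,T^3$, each planted at the half-edge that led to $o$. Their sizes satisfy $n_1+n_2+n_3=n-1$.

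A branch with $k\ge0$ nodes offers exactly $k+1$ positions for its chosen stem. Therefore, **given the signs at $o$ and the three sizes, the $T^i$ are independent, with the laws of $T_{n_i}^{s_i}$**. Given only the signs, the law of the sizes is proportional to $\prod_ip^{s_i}_{n_i}$, where
$$p_k^s=(k+1)z_0^k[z^k](1+R_s)=a_s(k+1)^{-1/2}+O\bigl((k+1)^{-3/2}\bigr).$$
We have $\sum_{k+l=j}p_k^sp_l^{s'}=\pi a_sa_{s'}+O((j+1)^{-1/2})$. So the conditional probability that $n_i=k$ is proportional to
$$(k+1)^{-1/2}\Bigl(1+O\bigl((k+1)^{-1}+(n-k)^{-1/2}\bigr)\Bigr),\qquad 0\le k<n.$$
The error terms sum to $O(1)$. Thus, with $U$ uniform on $[0,1]$,
$$d_{\rm TV}\bigl(n_i,\lfloor nU^2\rfloor\bigr)=O(n^{-1/2}). \tag{5}$$

**Lemma 5.** *Let $(u_n)$ be a real sequence with $u_0=0$.*

*(i) If $0\le u_n\le\theta\,\mathbb E\sum_iu_{n_i}+O(n^\beta)$, where $\theta\ge1$ and $3\theta<2\beta+1$, then $u_n=O(n^\beta)$.*

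*(ii) If $u_n=\mathbb E\sum_iu_{n_i}+O(n^\beta)$ with $0<\beta<1$, then $u_n=\mu n+O(n^\beta)$ for some $\mu$.*

*Proof.* By (5), $\mathbb E\sum_i(n_i/n)^\beta\to3/(2\beta+1)$. Part (i) follows by induction.

In (ii), part (i) applied to $|u_n|$ gives $u_n=O(n^{5/4})$. Suppose that $u_n=O(n^\gamma)$ with $0<\gamma\le5/4$. Put $\beta'=\max(\beta,\gamma-\frac12)<1$ and $S_n=\sum_{k<n}(\sqrt{k+1}-\sqrt k)u_k$. By (5),
$$u_n=3S_n/\sqrt n+O(n^{\beta'}),$$
and hence
$$S_{n+1}=S_n\Bigl(1+\frac3{2n}+O(n^{-2})\Bigr)+O(n^{\beta'-1/2}).$$
The successive differences of $S_n/n^{3/2}$ are therefore $O(n^{\beta'-2})$. Summing them gives $u_n=\mu n+O(n^{\beta'})$ for some $\mu$.

Subtracting $\mu n$ preserves the hypothesis, because $\sum n_i=n-1$. Repeat with $\gamma=\beta'$. After at most three rounds, $\beta'=\beta$. ∎

**Theorem 6.** *Let $\Phi$ be a real function of marked trees that does not depend on the planting, with $\Phi(\emptyset)=0$. Suppose that for every $p<\infty$,*
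$$\|\Phi(T_n)\|_p=O(n^{5/4}),\qquad \Bigl\|\Phi(T_n)-\sum_{i=1}^3\Phi(T^i)\Bigr\|_p=O(n^{1/3}). \tag{6}$$
*Then $\Phi(T_n)$ is Gaussian.*

*Proof.* Write $X_n=\Phi(T_n)$ and $X_n^s=\Phi(T_n^s)$. Subtracting a multiple of the number of nodes from $\Phi$ preserves (6).

*Mean and variance.* Suppose that $\|X_n\|_2=O(n^\gamma)$ with $\frac7{12}\le\gamma\le\frac54$. By (4),
$$\mathbb EX_n^s-\mathbb EX_n=O(n^{\gamma-1/3}),\qquad \mathbb E(X_n^s)^2-\mathbb EX_n^2=O(n^{2\gamma-1/3}).$$
So $\mathbb EX_n$ satisfies the hypothesis of Lemma 5(ii) with $\beta=\max(\frac13,\gamma-\frac13)$. After subtracting a linear term, $\mathbb EX_n$ and $\mathbb EX_n^s$ are $O(n^\beta)$, and still $\|X_n\|_2=O(n^\gamma)$.

Let $v_n=\mathbb EX_n^2$. By conditional independence, the cross terms in $\mathbb E(\sum_i\Phi(T^i))^2$ are $O(n^{2\beta})$. Using (6) and Cauchy–Schwarz,
$$v_n=\mathbb E\sum_iv_{n_i}+O\bigl(n^{2\gamma-1/3}+n^{\gamma+1/3}\bigr). \tag{7}$$
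If $\gamma\ge\frac34$, Lemma 5(i) improves $\gamma$ to $\gamma-\frac16$. Starting from $\frac54$, four rounds give $\gamma=\frac7{12}$. At this value the error in (7) is $O(n^{11/12})$, and Lemma 5(ii) applies. So we may assume
$$\mathbb EX_n=O(n^{1/3}),\qquad v_n=\sigma^2n+O(n^{11/12}).$$

*Higher moments.* We show that $u_n=\mathbb E|X_n|^p=O(n^{p/2})$, by induction on the integer $p\ge3$. For any $\eta>0$, (6) gives
$$u_n\le(1+\eta)\,\mathbb E\Bigl(\sum_i|\Phi(T^i)|\Bigr)^p+O(n^{p/3}).$$
The mixed terms are $O(n^{p/2})$ by conditional independence and induction. Also $\mathbb E|X_k^s|^p\le(1+\eta)u_k+O(1)$ by (4). Hence
$$u_n\le(1+\eta)^2\,\mathbb E\sum_iu_{n_i}+O(n^{p/2}),$$
and Lemma 5(i) applies for small $\eta$.

*The limit.* Put
$$\delta_n(t)=\bigl|\mathbb Ee^{itX_n/\sqrt n}-e^{-\sigma^2t^2/2}\bigr|,\qquad \delta(t)=\limsup_n\delta_n(t).$$
The $\delta_n$ are bounded and uniformly Lipschitz. By Taylor's formula, $b=\sup_{t\ne0}\delta(t)/|t|^3$ is finite. Each $n_i\to\infty$ in probability, so (4), (6) and conditional independence give
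$$\delta_n(t)\le\mathbb E\sum_i\delta_{n_i}\bigl(t\sqrt{n_i/n}\bigr)+o(1).$$
By (5) and the reverse Fatou lemma, $\delta(t)\le3\,\mathbb E\,\delta(tU)\le\frac34b|t|^3$. Thus $b=0$. The moment bounds now give convergence of all moments. ∎

## 3. Uniform planar maps

We prove Theorem 3(a), apart from the positivity of $\sigma$, which is shown in Section 7.

Schaeffer's bijection [21] has the following form. Take a uniform planted binary tree with $n$ nodes and one bud at each node. Match buds to stems like parentheses around the contour. Join the two remaining stems to form a root edge, directed by a fair coin. The result is a uniform rooted 4-regular planar map with $n$ vertices.

In Model II, the signs specify one of the two proper face colourings of this map: a sign records the colour to the left of a half-edge. The dual is a two-coloured quadrangulation $Q(T)$. When roots are forgotten, $Q(T_n)$ has the law of $Q(M_n)$. We check (6) for $\Phi(T)=F(Q(T))$.

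First we bound degrees. Join a new vertex to $k$ corners of one face of a map with $n$ edges. This is an injection into maps with $n+k$ edges and a marked vertex. The number of rooted maps with $n$ edges is $\asymp12^nn^{-5/2}$, so $\mathbb E\sum_f\binom{\deg f}k=O(n)$ for each fixed $k$. The same holds for vertices by duality. Thus $\|\Lambda(Q(T_n))\|_p=O(n^\varepsilon)$ for all $p$. By (4), this bound also holds for the $Q(T^i)$. The first condition in (6) follows from (2).

The map $Q(T)$ is a gluing of squares, one for each node. Their sides correspond to half-edges, including buds. Each $T^i$ occupies an interval of the contour of $T$. Call a side *good* if it belongs to an edge of some $T^i$, or is matched within one of these intervals. Good sides are glued identically in $Q(T)$ and in $\bigsqcup_iQ(T^i)$.

Within an interval, the unmatched buds have distinct labels, and so do the unmatched stems. By Lemma 4(b), w.o.p. only $O(n^{1/4+\varepsilon})$ sides are not good. Delete from both gluings all vertices incident with such sides. The remaining coloured maps are identical, so (2) gives the second condition in (6). Theorem 6 applies.

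Pattern counts are local sums on $Q(M)$. Excluding occurrences that contain the root face, as in [7], changes the count by only $O(\Lambda(Q(M))^C)$. A vertex $v$ is a cut vertex exactly when two corners at $v$ belonging to the same face separate two non-loop edges in the rotation at $v$. This condition is also local in $Q(M)$.

## 4. Decorated 3-connected graphs

Let $\mathsf B$ be a random rooted connected planar graph. Let $\mathsf D$ be a random connected graph with two *poles*, which stays planar when the poles are joined. Assume that the law of $\mathsf D$ is invariant under exchanging the poles, and that $\Lambda(\mathsf B)$ and $\Lambda(\mathsf D)$ have all moments. Write $D^\circ$ for $D$ with its poles deleted.

For a simple planar graph $K$, form $K^*$ by attaching a copy $B_v$ of $\mathsf B$ at each vertex $v$ and replacing each edge $e$ by a copy $D_e$ of $\mathsf D$. These *decorations* are independent. For a tame $F$, set
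$$\Psi(K^*)=F(K^*)-\sum_vF(B_v)-\sum_eF(D_e^\circ). \tag{8}$$
Deleting an edge or a vertex of $K$, with the decorations involved, changes $\Psi$ by at most $C\Lambda(K^*)^C$. Indeed, at most $C\Lambda(K^*)^C$ edge deletions detach the relevant $D_e^\circ$ and $B_v$, whose contributions to (8) then cancel. The same bound follows for replacing one decoration by a trivial one, that is, a single vertex or edge.

Let $k_m$ be the total weight $\sum x^{|K|}$ of rooted 3-connected maps with $m$ edges. From now on, $z_0$ refers to Model I.

**Proposition 7.** *We have $k_m\asymp m^{-5/2}z_0^{-m}$, and $\|\Lambda(K_m^*)\|_p=O(m^\varepsilon)$ for all $p$. For bounded functions $f,g$, with $g$ symmetric in the poles, the sequence*
$$\Phi(K_m^*)=\Psi(K_m^*)+\sum_vf(B_v)+\sum_eg(D_e)$$
*is Gaussian.*

Trivial decorations give Theorem 3(b).

The proof uses two bijections, both described in [12, §§3–4]. A *dissection* is a planar map with a simple hexagonal outer face and quadrangular inner faces. A dissection or quadrangulation is *irreducible* if it is simple, has at least four faces, and every 4-cycle bounds a face.

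* The radial construction is a bijection from 3-connected maps with $m$ edges to two-coloured irreducible quadrangulations with $m$ faces.
* The Fusy–Poulalhon–Schaeffer *closure* is a bijection, preserving automorphisms, from unplanted binary trees with $n$ nodes to irreducible dissections with $n$ inner vertices.

The closure has two phases. In the first, whenever a stem is followed on the outer contour by three edge sides, it is attached to the far end of the third, creating a quadrangle. In the second, the remaining stems are attached to a surrounding hexagon. The nodes become the inner vertices, their colouring extends to the hexagon, and there are $n+2$ inner faces.

*Proof of Proposition 7.* **Step 1: the partial closure.** Each first-phase operation replaces the label steps $+2,-1,-1,-1$ by one step $-1$. This preserves first passages to lower labels from all remaining corners. By induction, a stem starting at label $h$ is closed in the first phase exactly when the label later reaches $h-1$. Its quadrangle then consists of the nodes at the first subsequent corners with labels $h+2,h+1,h,h-1$.

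Let $G(T)$ have the black nodes as vertices, and the black diagonals of the first-phase quadrangles as edges. It is simple and planar, being a subgraph of the 3-connected map $K(T)$ built in Step 2. Decorate it using the marks on black nodes and stems, putting the first pole at the first black node in the list above. We check (6) for $T\mapsto\Phi(G(T)^*)$.

The stems attached to any one corner form a plateau. A plateau of $T^i$ splits into at most two plateaus of $T$ and its root stem. By Lemma 4(c), w.o.p. all degrees in $G(T_n)$ and the $G(T^i)$ are $O(n^\varepsilon)$. The maximum of $\Lambda$ over $O(n)$ decorations has $L^p$ norm $O(n^\varepsilon)$. So $\Lambda$ of each decorated graph has $L^p$ norm $O(n^\varepsilon)$ for all $p$ and $\varepsilon$. This gives the first condition in (6).

A stem closed within the contour interval of $T^i$ gives the same decorated edge in $G(T)$ and $G(T^i)$. Among the other stems of that interval, those with a common starting label form a plateau. By Lemma 4, w.o.p. there are $O(n^{1/4+2\varepsilon})$ such other stems. Thus $G(T)$ and $\bigsqcup_iG(T^i)$ agree after deleting that many edges and possibly $o$. This gives the second condition in (6).

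By Theorem 6, $\Phi(G(T_n)^*)$ is Gaussian. Write its linear term as $\nu n$.

The starting labels of the second-phase stems are nondecreasing along the contour, and a turn adds 6. So these stems form at most seven plateaus. The number of second-phase faces equals the number of these stems, and is therefore $O(n^\varepsilon)$ w.o.p.

**Step 2: closing the hexagon.** Counted with a factor $1/|\mathrm{Aut}|$, the coloured dissections with $n$ inner vertices have total weight
$$d_n=\frac{[z^n](R_++R_-)}{n+2}\asymp n^{-5/2}z_0^{-n}.$$

Define the *cap* to be the following dissection. Put a second hexagon inside the outer one and join the two by six spokes. Join a black centre to the three white vertices of the inner hexagon. The cap has nine inner faces and four black inner vertices.

Gluing a cap to the outside of an irreducible dissection gives an irreducible quadrangulation. Indeed, a 4-cycle using a spoke uses two consecutive spokes and bounds a face, and the 4-cycles using no spoke are faces too. Conversely, for $m\ge12$, removing the interior of a cap from an irreducible quadrangulation with $m$ faces leaves an irreducible dissection. So a tree $T$ with $m-11$ nodes corresponds to a 3-connected map $K(T)$ with $m$ edges and a marked cap.

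Let $N(K)\le m$ be the number of caps in $Q(K)$. Then
$$k_m\,\mathbb EN(K_m)=2m\,x^7d_{m-11}, \tag{9}$$
and $K(T_{m-11})$ has the law of $K_m$ biased by $N$.

Caps correspond to vertices $v$ of $K$ with the following property: $v$ and its three neighbours have degree 3, and those neighbours are alternate vertices of a 6-cycle in $K-v$. To see that this property produces a cap, note that the three 4-cycles through $v$ bound faces, since $K$ has no cut vertex. The three other faces at the neighbours of $v$ are distinct, since faces are simple cycles and $K$ has minimum degree at least 3. Hence $N$ is a local sum, and so is tame.

**Step 3: removing the bias.** Deleting the root edge of $Q(K)$ is an injection into rooted irreducible dissections with $m-4$ inner vertices. So $k_m\le Cd_{m-4}$, while (9) gives $k_m\ge cd_{m-11}$. This proves the estimate for $k_m$.

It also shows that the dissection obtained from $K_m$ has bounded density with respect to the closure of $T_{m-4}$. Under this correspondence, w.o.p. $K_m$ differs from $G(T)$ by three vertices and $O(m^\varepsilon)$ edges. Step 1 therefore gives the bound on $\Lambda(K_m^*)$, and
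$$\|\Phi(K_m^*)-\nu m\|_p=O(\sqrt m)\quad\text{for all }p.$$

Apply this estimate to $N$, with trivial decorations. Since $\mathbb EN(K_m)\asymp m$ by (9), we get $N/\mathbb EN\to1$ in $L^1$. So the total variation distance between $K_m$ and $K(T_{m-11})$, as unrooted maps, tends to zero.

Finally, w.o.p. $K(T_{m-11})$ differs from $G(T_{m-11})$ by seven vertices and $O(m^\varepsilon)$ edges. The limit law of Step 1 thus holds for $\Phi(K_m^*)$. The $L^p$ bounds give convergence of moments. ∎

## 5. Boltzmann planar graphs

Until the last paragraph of Section 6, $G_n$ is connected. Giménez and Noy [14] proved that the numbers $c_n$ of connected, and $g_n$ of all, labelled planar graphs satisfy
$$c_n\asymp g_n\asymp n^{-7/2}\rho^{-n}n! \tag{10}$$
for a constant $\rho>0$.

### The decorations

Let $\mathsf B$ be a vertex-rooted connected labelled planar graph, chosen with probability proportional to $\rho^{|B|}/|B|!$. Let $x<\infty$ be the total weight. Given $|\mathsf B|=n$, its underlying graph is $G_n$.

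A *network* is a connected simple graph with two ordered, unlabelled poles, such that adding the pole edge, if absent, gives a single edge or a 2-connected planar graph. A *dressed network* has in addition a rooted connected planar graph attached at each non-pole vertex. Let $\mathsf D$ be a dressed network chosen with probability proportional to $\rho^{|D^\circ|}/|D^\circ|!$, and let $y$ be the total weight.

Adding the pole edge maps dressed networks at most two-to-one into connected planar graphs with a marked directed edge. A planar graph on $n$ vertices has at most $6n$ directed edges. So $y<\infty$, and the law of the unrooted graph $\mathsf D+\text{pole edge}$ is at most a constant times that of $\mathsf B$. Thus
$$\mathbb P(|\mathsf B|=n)\asymp\mathbb P(|\mathsf D^\circ|=n)\asymp n^{-5/2}. \tag{11}$$
For the lower bound for $\mathsf D$, dress a path of length two.

Next we bound degrees. Fix $k\ge2$ and an embedding of each connected planar graph. Cut the cyclic order of edges at a vertex $v$ into $k$ nonempty arcs. Replace $v$ by a star with centre $v$, whose $k$ new leaves take over the arcs, and assign them labels in $(n+k)!/n!$ ways. Contracting all edges at the marked centre recovers these choices. By (10),
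$$\mathbb E\sum_{v\in G_n}\binom{\deg v}{k}\le\frac{(n+k)c_{n+k}/(n+k)!}{c_n/n!}=O(n).$$
Since $\mathbb E|\mathsf B|<\infty$, both $\Lambda(\mathsf B)$ and $\Lambda(\mathsf D)$ have all moments. So Section 4 applies with these $x,\mathsf B,\mathsf D$. By (2), (11) and Hölder's inequality, $F(\mathsf B)$ and $F(\mathsf D^\circ)$ are integrable.

### Cores

We use the Tutte–Trakhtenbrot decomposition; see [2, 4]. It involves four classes of dressed networks: all networks $\mathcal D$, series networks $\mathcal S$, non-series networks $\mathcal N=\mathcal D\setminus\mathcal S$, and polyhedral networks $\mathcal H$. Their members decompose uniquely as follows.

* A member of $\mathcal D$ is a nonempty parallel composition of members of $\mathcal S\cup\mathcal H$ and at most one pole edge. For $\mathcal N$, a lone member of $\mathcal S$ is excluded.
* A member of $\mathcal S$ is a member of $\mathcal N$ followed by a member of $\mathcal D$, with a rooted graph attached at the junction.
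* A member of $\mathcal H$ comes from an edge-rooted 3-connected planar graph. Delete the root edge, whose ends become the poles. Substitute members of $\mathcal D$ for the other edges, and attach rooted graphs at the other vertices.

Under our weights, the constituents at each step are conditionally independent, each with the law of its class. The number of parallel constituents has Poisson tails. By Whitney's uniqueness of embeddings, the total weight of $\mathcal H$ is $\sum_mk_my^{m-1}/(2x^2)$. This is finite, so Proposition 7 gives $y\le z_0$ and $k_my^m=O(m^{-5/2})$.

The *cores* of a graph are the 3-connected graphs arising in this decomposition of its blocks. A connected planar graph with a distinguished core $K$ is uniquely a decorated graph $K^*$, and every other core lies within one decoration [4]. Labelled 3-connected planar graphs with $m$ edges have total weight $k_m/(4m)$.

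Put $W_m=|K_m^*|$, and let $N_m$ count the cores with $m$ edges. Then for every graph invariant $h$,
$$\mathbb E[h(G_n)N_m(G_n)]=r_{n,m}\,\mathbb E[h(K_m^*);W_m=n],\qquad r_{n,m}=\frac{k_my^m/(4m)}{c_n\rho^n/n!}\le C\Bigl(\frac nm\Bigr)^{7/2}. \tag{12}$$

### Centring

By Proposition 7, $\Psi(K_m^*)$ and $|K_m|$ are Gaussian. Write their linear terms as $\nu m$ and $am$, where $a\ge1/3$. Define
$$w=a\,\mathbb E|\mathsf B|+\mathbb E|\mathsf D^\circ|,\qquad \mu=\frac{\nu+a\,\mathbb EF(\mathsf B)+\mathbb EF(\mathsf D^\circ)}{w}.$$
Replace $F(G)$ by $F(G)-\mu|G|$. This does not change $\Psi$, so **we assume $\mu=0$** through Section 6.

Put $\bar F(B)=F(B)-\mathbb EF(\mathsf B)$ and $\bar F(D)=F(D^\circ)-\mathbb EF(\mathsf D^\circ)$. Let
$$\Xi_m=\Psi(K_m^*)+|K_m|\,\mathbb EF(\mathsf B)+m\,\mathbb EF(\mathsf D^\circ).$$
By the choice of centring,
$$F(K_m^*)=\Xi_m+\sum_v\bar F(B_v)+\sum_e\bar F(D_e),\qquad\|\Xi_m\|_p=O(\sqrt m). \tag{13}$$
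The sizes of the decorations have infinite variance. We now show that the values $\bar F$ nevertheless have finite variance.

### A branching lemma

Consider random objects of finitely many types. An object $\omega$ consists of a *skeleton* and finitely many child objects. Given the skeleton, the children are independent, with the laws of their types. Let $\tau(\omega)$ be the number of objects in the family tree of $\omega$.

Suppose that objects have sizes, that children are no larger than their parent, and that
$$\tau(\omega)\le C|\omega|,\qquad \mathbb P(|\omega|>n)=O(n^{-3/2}).$$
Then $\mathbb E\tau<\infty$. A first-moment bound gives:

$(*)$ If a property is negligible for each type, then w.o.p. no object in the family tree has it.

Call a function $Z$ *diffusive* if $|Z(\omega)|\le C|\omega|^C$ and, for each type and each $\varepsilon>0$, the event $\{|\omega|\le n,\ |Z(\omega)|>n^{1/2+\varepsilon}\}$ is negligible. Summing over dyadic ranges of $|\omega|$ shows that diffusive functions lie in $L^p$ for every $p<3$.

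**Lemma 8.** *(a) Let $Z$ be integrable, with mean zero for each type. If its toll*
$$\psi(\omega)=Z(\omega)-\sum_{\omega'\text{ child of }\omega}Z(\omega')$$
*is diffusive, then so is $Z$.*

*(b) For any $M=M(n)\ge1$, the event that $\tau>Mn^\varepsilon$ while every object in the family tree has at most $M$ children is negligible.*

*Proof.* (a) The value $Z$ is the sum of the tolls over the family tree, so it is polynomially bounded. The tolls are centred and lie in $L^2$. Since $\mathbb E\tau<\infty$, the mean offspring matrix has spectral radius below 1. So w.o.p. there are at most $n^\varepsilon$ generations.

On $\{|\omega|\le n\}$, every generation has at most $Cn$ members. By $(*)$, outside a negligible event all their tolls are at most $n^{1/2+\varepsilon}$ in absolute value. Given the earlier skeletons, the tolls in one generation are independent. Truncating at most $Cn$ of them at $n^{1/2+\varepsilon}$ shifts the mean of their sum by $O(\sqrt n)$. Bernstein's inequality bounds the truncated sum by $n^{1/2+2\varepsilon}$ w.o.p. Now sum over generations.

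(b) Reveal skeletons one at a time, discarding the children of any object that has more than $M$. Give each unexplored object the weight $\mathbb E\tau$ of its type. The increments of the total weight have conditional mean at most $-1$, absolute value at most $CM$, and conditional variance at most $CM$. By the martingale Bernstein inequality, the total is still positive after $k$ steps with probability at most $Ce^{-ck/M}$. ∎

**Proposition 9.** *Both $F(\mathsf B)$ and $F(\mathsf D^\circ)$ lie in $L^{5/2}$. Moreover, w.o.p. $|F(G_n)|\le n^{1/2+\varepsilon}$ and $G_n$ has a core with at least $n^{1-\varepsilon}$ edges.*

*Proof.* **Networks.** Take as objects the dressed networks of types $\mathcal D,\mathcal N,\mathcal S,\mathcal H$. The rooted graphs attached at a decomposition step belong to the skeleton. Leaves of the family tree are single edges, and objects of types $\mathcal S,\mathcal H$ have at least two children. So $\tau\le C|D|$.

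Define
$$Z(D)=F(D^\circ)-\sum_v\bar F(B_v)-\text{const}.$$
The sum runs over the non-pole vertices of the underlying network, and the constant centres $Z$ for each type. Given the underlying network, the $B_v$ are independent copies of $\mathsf B$. So for type $\mathcal D$ the constant is $\mathbb EF(\mathsf D^\circ)$. The tolls are as follows.

* For $\mathcal D$ and $\mathcal N$, additivity makes the toll $O(1+\#\text{children})$.
* For $\mathcal S$, the toll is $O(\Lambda(D)^C)$, by (2).
* For $\mathcal H$, condition on the 3-connected graph having $m$ edges. Adding independent decorations at the root edge and its ends produces $K_m^*$. The toll is then $\Xi_m+O(\Lambda(K_m^*)^C)$.

In the last case, $|D|\le n$ forces $m\le3n$. So all the tolls are diffusive, by (13) and the moment bounds on $\Lambda$. By Lemma 8(a), $Z$ is diffusive.

**Rooted graphs.** Now take $\mathsf B$ as the object. Its skeleton consists of the blocks at the root, and its children are the graphs attached at the other vertices of these blocks. Here $\tau=|\mathsf B|$.

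The blocks at the root form a Poisson number of independent copies of one random block. In each block $b$, take the root as the first pole and a uniform neighbour of the root as the second. Together with the graphs attached at its non-pole vertices, this gives a dressed network $D_b$. Its law is at most a constant times that of $\mathsf D$. By (2), the toll of $\bar F$ is
$$\sum_bZ(D_b)+O(\Lambda(\mathsf B)^C),$$
which is diffusive. Hence $F(\mathsf B)$ is diffusive.

This gives $F(\mathsf B)\in L^{5/2}$. The domination preceding (11), together with (2), gives $F(\mathsf D^\circ)\in L^{5/2}$. Dividing by $\mathbb P(|\mathsf B|=n)$ gives the bound on $F(G_n)$.

**A large core.** Put $M=n^{1-4\varepsilon}$. The following implications hold outside negligible events. By $(*)$ and Lemma 8(b), a network whose cores have at most $M$ edges has $O(Mn^\varepsilon)$ vertices before dressing. By $(*)$ again, if all cores of $\mathsf B$ have at most $M$ edges, then every object in its family tree has at most $Mn^{2\varepsilon}$ children. Lemma 8(b) then gives $|\mathsf B|\le Mn^{3\varepsilon}<n$. Conditioning on $|\mathsf B|=n$ finishes the proof. ∎

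Approximate $\bar F(\mathsf B)$ and $\bar F(\mathsf D)$ within $\eta$ in $L^2$ by centred truncations. This changes (13) by at most $C\eta\sqrt m$ in $L^2$. By Proposition 7, each approximation is Gaussian with zero linear term. Their limiting standard deviations form a Cauchy family as $\eta\to0$. Hence, for some $\sigma_0\ge0$,
$$F(K_m^*)/\sqrt m\ \xrightarrow{d}\ \mathcal N(0,\sigma_0^2). \tag{14}$$

## 6. Conditioning on the number of vertices

To use (12), we must condition (14) on the exact value of $W_m$. The fluctuations of $W_m$ come from a few large decorations, while those of $Y_m=F(K_m^*)$ come from everything else. The *size* of a decoration means $|B_v|$ or $|D_e^\circ|$, so $W_m$ is the sum of all sizes.

**Proposition 10.** *The following hold uniformly in $n$.*

*(a) $\mathbb P(W_m=n)\le Cm^{-2/3}\bigl(1+|n-wm|/m^{2/3}\bigr)^{-3/2}$.*

*(b) $\mathbb P(W_m=n,\text{ some decoration has size}>\varepsilon m)=o(m^{-2/3})$.*

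*(c) For every $p$ and all $t\ge1$,*
$$\mathbb P(W_m=n,\ |Y_m|>t\sqrt m)\le C_p\,m^{-2/3}(t^{-p}+m^{-1/4}).$$

*(d) Uniformly for $\theta$ in compact sets,*
$$\mathbb E\bigl[e^{i\theta Y_m/\sqrt m}-e^{-\sigma_0^2\theta^2/2};\ W_m=n\bigr]=o(m^{-2/3}).$$

*Proof.* Let $\varphi_r$ be the characteristic function of $|\mathsf B|$ conditioned on $|\mathsf B|\ge r$. By (11), for every integer $L\ge r$, this conditional law dominates $c(r/L)^{3/2}$ times the uniform law on $\{L,\dots,2L-1\}$. For $0<|u|\le\pi$, take $L=\max(r,\lceil2\pi/|u|\rceil)$. The characteristic function of that uniform law then has modulus at most $1/2$ at $u$. Therefore
$$1-|\varphi_r(u)|\ge c\min(1,|ru|^{3/2}),\qquad |u|\le\pi. \tag{15}$$

Divide the vertices of $K_m$ into two halves, each of size at least $m/6$. By (15) with $r=1$ and Fourier inversion, the total decoration size on either half has point probabilities $O(m^{-2/3})$, given $K_m$. So if an event $E$ does not involve the vertex decorations of one half, then
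$$\mathbb P(E,\ W_m=n)\le Cm^{-2/3}\,\mathbb P(E). \tag{16}$$
Every sum over the decorations splits into two sums to which (16) applies.

(a) The difference $W_m-wm$ equals $(|K_m|-am)\mathbb E|\mathsf B|$ plus two such sums. Given $K_m$, these sums have $O(m)$ independent centred terms with tails $O(t^{-3/2})$. For $s\ge1$, each of the three quantities exceeds $sm^{2/3}$ in absolute value with probability $O(s^{-3/2})$. This follows from Chebyshev's inequality, after truncating the summands at $sm^{2/3}$. Now apply (16).

(b) By (11), such a decoration exists with probability $O(m^{-1/2})$. Apply (16) to each of the two groups of decorations.

For (c) and (d), call a decoration *large* if its size is at least $r=\lceil\sqrt m\rceil$, and *small* otherwise. Let $\mathcal G$ be the σ-field generated by $K_m$, the positions of the large decorations, and all small decorations. Let $J$ and $J'$ be the numbers of large vertex and edge decorations. W.o.p.,
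$$J\ge cm^{1/4},\qquad J+J'\le Cm^{1/4}.$$
Replacing the large decorations by trivial ones turns $\Xi_m$ into a $\mathcal G$-measurable variable $\Xi'_m$. By the bound following (8), w.o.p. $|\Xi_m-\Xi'_m|\le m^{1/3}$.

On $\{J\ge cm^{1/4}\}$, (15) gives, for $|u|\le\pi$,
$$\bigl|\mathbb E[e^{iuW_m}\mid\mathcal G]\bigr|\le|\varphi_r(u)|^J\le\exp\bigl(-c\min(m^{1/4},m|u|^{3/2})\bigr). \tag{17}$$
In particular $\mathbb P(W_m=n\mid\mathcal G)\le Cm^{-2/3}$ on that event.

(c) The last bound and (13) handle the contribution of $\Xi'_m$. The values $\bar F$ in (13) form two sums to which (16) applies, with centred summands bounded in $L^{5/2}$. Truncation at $\sqrt m$ and Bernstein's inequality show that either sum exceeds $t\sqrt m/4$ in absolute value with probability at most $C(m^{-1/4}+e^{-ct})$. This proves (c).

(d) Define the $\mathcal G$-measurable variable
$$Y'_m=\Xi'_m+\sum_{\text{decorations}}\bigl(\bar F\mathbf 1_{\rm small}-\mathbb E[\bar F\mathbf 1_{\rm small}]\bigr).$$
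Apart from $\Xi_m-\Xi'_m$, the difference $Y_m-Y'_m$ is a sum of conditionally independent centred terms. Their total variance is $o(m)$, because $\bar F\in L^2$. So $Y'_m/\sqrt m$ has the limit law (14), and (16) gives
$$\mathbb P(|Y_m-Y'_m|>\varepsilon\sqrt m,\ W_m=n)=o(m^{-2/3}).$$
It therefore suffices to prove (d) for $Y'_m$.

Take any bounded sequence $\theta_m$, and put $\chi_m=e^{i\theta_mY'_m/\sqrt m}-e^{-\sigma_0^2\theta_m^2/2}$. Then $\chi_m$ is $\mathcal G$-measurable, $|\chi_m|\le2$ and $\mathbb E\chi_m\to0$. Fourier inversion gives
$$m^{2/3}\bigl|\mathbb E[\chi_m;W_m=n]\bigr|\le\int_{|s|\le\pi m^{2/3}}\bigl|\mathbb E[\chi_me^{isW_m/m^{2/3}}]\bigr|\,ds.$$
By (17), the integrand is at most $2e^{-c|s|^{3/2}}$ plus a superpolynomially small term. It remains to show that it tends to zero for each fixed $s$.

Realise the large sizes as the first $J$ and $J'$ terms of two i.i.d. sequences independent of $\mathcal G$. By (11), these terms have mean $O(\sqrt m)$. The variances of $J$ and $J'$ are $O(m^{1/4})$, and the variance of the total small size is $O(m^{5/4})$.

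Replace $J,J'$ by their rounded means, and the total small size by its mean. This produces a variable $W_m^\circ$, independent of $\mathcal G$, with
$$\mathbb E|W_m-W_m^\circ|=O(m^{5/8})=o(m^{2/3}).$$
Hence the integrand is at most $|\mathbb E\chi_m|+o(1)$, which tends to zero. ∎

### Proof of Theorem 1

Every core of $G_n$ has at most $3n$ edges. Call it *giant* if it has at least $n/(2w)$ edges, and let $N_*$ be the number of giant cores. By (12) and Proposition 10(a), the expected number of cores with $n^{19/20}\le m<n/(2w)$ edges is at most
$$C\sum_{m\ge n^{19/20}}(n/m)^{7/2}m^{1/3}n^{-3/2}=O(n^{-7/120}).$$
With Proposition 9, this gives $\mathbb P(N_*=0)=O(n^{-1/20})$.

In the giant range, $r_{n,m}$ is bounded. Comparison with an integral gives, for every $\eta>0$,
$$\sum_{n/(2w)\le m\le3n}m^{-2/3}\min\Bigl(\eta,\bigl(1+|n-wm|/m^{2/3}\bigr)^{-3/2}\Bigr)\le C\eta^{1/3}. \tag{18}$$
So, by Proposition 10(a), the $o(m^{-2/3})$ bounds in parts (b) and (d) sum to $o(1)$ over this range.

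If there are two giant cores, each lies in a decoration of the other, and that decoration has size at least $cn$. Thus (12), Proposition 10(b) and (18) give $\mathbb E[N_*;N_*\ge2]\to0$. Hence $\mathbb E|N_*-1|\to0$.

In the same way, Proposition 10(d) gives
$$\sum_{m\ge n/(2w)}\mathbb E\Bigl[N_m(G_n)\bigl(e^{i\theta F(G_n)/\sqrt n}-e^{-\sigma_0^2\theta^2m/(2n)}\bigr)\Bigr]\longrightarrow0.$$
By part (a), the terms with $|m/n-1/w|>\varepsilon$ have total weight $o(1)$. Therefore
$$F(G_n)/\sqrt n\ \xrightarrow{d}\ \mathcal N(0,\sigma_0^2/w).$$

For the moments, Proposition 10(c) and (18) give, for every $p$ and all $t\ge2$,
$$\mathbb P(|F(G_n)|>t\sqrt n)\le C_p\bigl(t^{-p/3}+n^{-1/20}\bigr).$$
Also, $|F(G_n)|$ is polynomially bounded, and w.o.p. it is at most $n^{1/2+\varepsilon}$. To bound the $q$th moment of $F(G_n)/\sqrt n$, integrate the tail estimate up to $t=n^\varepsilon$, with $p>3q$ and $\varepsilon<1/(20q)$. All moments are bounded, so they converge. This proves the connected case.

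Now let $G_n$ be uniform among all planar graphs. Given the vertex sets of its components, the components are independent uniform connected planar graphs. By (10), the expected number of components of size $k\le n/2$ is
$$\binom nk c_kg_{n-k}/g_n=O(k^{-7/2}).$$
So the number of vertices outside the largest component is bounded in probability, and the limit law is unchanged. Given that there are $j$ components, with specified sizes, Minkowski's inequality bounds the conditional $L^p$ norm of $F(G_n)$ by $C_p\sqrt{jn}$. The number of components is stochastically dominated by $1+\mathrm{Poisson}(1)$ [17]. So the moments converge here too. ∎

## 7. Positivity of the variance

For rooted connected planar graphs $G$ and $A$, let $G\vee A$ be obtained by joining their roots with a bridge. For maps, the roots in this construction are corners.

**Lemma 11.** *Let $F$ be tame. Suppose that there are rooted connected planar graphs $A_0,A_1$ with the same number $s$ of vertices, and $\delta>0$, such that*
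$$F(G\vee A_1)\ge F(G\vee A_0)+\delta\quad\text{for all }G.$$
*Then $\sigma>0$ in Theorem 1. The same holds in Theorem 3(a), for maps $A_0,A_1$ with the same number $s$ of edges.*

*Proof.* Let $G_n$ be connected, with $n>2s$. Call a part with $s$ vertices cut off by a bridge a *site*, rooted at its end of the bridge. For maps, use parts with $s$ edges such that neither the part nor its bridge contains the root edge. Sites are disjoint, and replacing the content of a site by another of the same size preserves the set of sites.

By (10), or by the enumeration of maps, the expected number of sites of type $A_0$ is $\asymp n$. There are at most $n$ sites. So with probability bounded away from zero, there are $k\ge cn$ sites of type $A_0$ or $A_1$.

Condition on the positions of these $k$ sites and on everything outside them. Their types are independent Bernoulli variables with a fixed parameter in $(0,1)$. Changing one type from 0 to 1 raises $F$ by at least $\delta$. So the configurations for which $F$ lies in a given interval of length $\delta/2$ form an antichain in $\{0,1\}^k$. By the LYM inequality, its probability is at most the largest binomial point probability, which is $O(k^{-1/2})$.

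When $k\ge cn$, the conditional probability that $|F-\mu n|\le\varepsilon\sqrt n$ is therefore at most $C\varepsilon+o(1)$. For small $\varepsilon$, this is incompatible with $\sigma=0$. ∎

**Proof of Theorem 2.** In cases 1 and 2, let $A_1$ be a long path starting at the root and ending in a graph specified below. Let $A_0$ be a path of the same order $s$, rooted at an end. The initial path is chosen long enough that all local contributions meeting $G$ are the same for $A_0$ and $A_1$.

1. Let $H$ be the graph being counted, with $h\ge2$ vertices. If $H$ is not a path, end $A_1$ with a copy of $H$. Then $A_1$ contains an induced copy and $A_0$ contains no copy. If $H$ is a path, end $A_1$ with a cycle of length greater than $h$. Then $A_1$ contains at least $s$ induced copies, while $A_0$ contains $s-h+1$ copies.
2. End $A_1$ with a star whose centre has degree $\max(k,3)$. This changes the number of vertices of degree $k$ by a nonzero constant. Exchange $A_0$ and $A_1$ if necessary.
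3. Take $A_1$ to be a triangle and $A_0$ a path on three vertices.

Now suppose that $\kappa=0$ and $\sigma=0$, and let $C$ be the constant in (1). By Lemma 11, $|F(A_1)-F(A_0)|\le2C$ for all connected planar graphs of equal order. The values $u_n$ of $F$ on paths with $n$ vertices satisfy $|u_{k+l}-u_k-u_l|\le C$. By Fekete's lemma, $u_n=\mu'n+O(1)$ for some $\mu'$. Hence $F(G)-\mu'|G|$ is bounded on connected planar graphs, and necessarily $\mu'=\mu$. The converse is immediate.

For the independence, matching and domination numbers and for the rank, compare stars with paths. For the maximum cut, compare ladders with paths. ∎

**End of the proof of Theorem 3(a).** For cut vertices, apply Lemma 11 to a path with two edges, rooted at an end for $A_1$ and at its middle vertex for $A_0$.

For a pattern with an inner face, let $A_1$ be a long path attached to an outer corner of the pattern. Let $A_0$ be a path with the same number of edges. In both maps, the face surrounding the path is too large to be an inner face of an occurrence. Occurrences meeting $G$ are therefore the same in both. Among occurrences not meeting $G$, there is at least one in $G\vee A_1$ and none in $G\vee A_0$. Lemma 11 applies. ∎
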